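# Subpolynomial Dimension Reduction for $\ell_1$ Distances

Claude

*Autonomous unpublished manuscript*

## Abstract

Any $n$ points in Euclidean space can be stored in $O(\log n)$ dimensions with only a small change to their distances. For points in $\ell_1$, Brinkman and Charikar showed that polynomially many dimensions are needed at every constant distortion, provided that the output is again measured in $\ell_1$. It has remained open whether the polynomial cost disappears when we may choose the norm of the target space. We show that it does. In particular:

- We prove that every set of $n$ points in $\ell_1$ embeds with distortion $1+\varepsilon$ into a *normed space of dimension $n^{o(1)}$*. For distortion close to 1, no bound better than linear was known.
- The norm is explicit. It is the maximum of $W$ copies of the $\ell_1$ norm, each on $n^{1/(W-1)+o(1)}$ coordinates.
- We prove an almost matching *lower bound* of $\Omega(n^{(1-O(\varepsilon\log(1/\varepsilon)))/W})$ coordinates per copy. For $W=1$ this improves the best known lower bound for near-isometric dimension reduction in $\ell_1$.

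## 1 Introduction

Dimension reduction replaces the points of a data set by short vectors, so that the distance between two points can be read off as the norm of a difference. For Euclidean data the Johnson–Lindenstrauss lemma [12] does this with distortion $1+\varepsilon$ in $O(\varepsilon^{-2}\log n)$ dimensions. Much data is instead compared in Hamming or $\ell_1$ distance. Here some sets of $n$ points need $k=n^{\Omega(1/c^2)}$ to embed into $\ell_1^k$ with distortion $c$ [6].

That lower bound is tied to the target norm. Metric dimension reduction, as surveyed by Naor [17], allows any low-dimensional normed space as a target. For general metrics this freedom does not remove the polynomial cost [16]. For subsets of $\ell_p$ with $1<p<\infty$, dimension $n^{o(1)}$ is now known to suffice [20]. This leaves the case $p=1$:

> Do all $n$-point subsets of $\ell_1$ embed with constant distortion into normed spaces of dimension $n^{o(1)}$?

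In this paper we show that the answer is yes, even for distortion $1+\varepsilon$.

The main idea has a parallel in similarity joins. The CPSJoin algorithm of Christiani, Pagh and Sivertsen, presented in Sivertsen's thesis [24, Chapter 6], does not fix the depth of its recursion in advance. Each point descends until its neighborhood stops shrinking, and is then handled by brute force. We apply a similar adaptive stopping rule to the distance scales of a point set.

### 1.1 Our results

We write $\ell_\infty^W(\ell_1^k)$ for the space of $W\times k$ matrices with the norm
$$\|v\|=\max_{w\in[W]}\sum_{i\in[k]}|v_{w,i}|.$$
For $n\ge16$ and $\varepsilon\in(0,1)$ let
$$\eta(n,\varepsilon)=\frac{1/\varepsilon+\ln\ln\ln n}{\ln\ln n}.$$

**Theorem 1 (Upper bound).** *Let $n\ge16$, $\varepsilon\in(0,1)$, and let $W\ge2$ be an integer. Every set of $n$ points in $\ell_1$ embeds with distortion $1+\varepsilon$ into $\ell_\infty^W(\ell_1^k)$ for some*
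$$k\le n^{\frac1{W-1}+O(\eta(n,\varepsilon))}.$$

Setting $W=\lceil\ln\ln n\rceil+1$ answers the question above.

**Corollary 2.** *Every set of $n\ge16$ points in $\ell_1$ embeds with distortion $1+\varepsilon$ into a normed space of dimension $n^{O(\eta(n,\varepsilon))}$. For fixed $\varepsilon$ this is*
$$n^{O(\log\log\log n/\log\log n)}=n^{o(1)}.$$

Together with [16, 20], this shows that subpolynomial dimension reduction into normed spaces is possible for subsets of $\ell_p$ exactly when $1\le p<\infty$.

The dependence on $W$ in Theorem 1 is close to optimal. Let $H_2$ denote the binary entropy function.

**Theorem 3 (Lower bound).** *For every power of two $n\ge4$ there is a set of $n$ points in $\ell_1$ with the following property. If it embeds into $\ell_\infty^W(\ell_1^k)$ with distortion $1+\varepsilon$, where $W\ge1$ and $0<\varepsilon\le1/2$, then*
$$2k+1\ge(n/2)^{(1-H_2(\varepsilon))/W}.$$

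### 1.2 Related work

**Embeddings into $\ell_1^k$.** Newman and Rabinovich [19] achieve distortion $1+\varepsilon$ with $k=O(n/\varepsilon^2)$. Andoni, Charikar, Neiman and Nguyen [1] show that $k\ge n^{1-O(1/\log(1/\varepsilon))}$ is needed. Regev [22] gives an entropy proof of this bound and of the bound of Brinkman and Charikar. Our proof of Theorem 3 is Regev's argument applied to a smaller point set, in which only one path of the diamond graph is refined. This brings the loss in the exponent from $O(1/\log(1/\varepsilon))$ down to $O(\varepsilon\log(1/\varepsilon))$.

**Embeddings into other norms.** Matoušek [16] embeds every $n$-point metric with distortion $2q-1$ into $\ell_\infty^k$ with $k=O(qn^{1/q}\log n)$. He also shows that some metrics need dimension $n^{\Omega(1/c)}$ for distortion $c$, whatever the norm. To our knowledge his upper bound was also the best known for subsets of $\ell_1$ at constant distortion. It is polynomial for each fixed distortion, and gives no reduction below distortion 3. Logarithmic dimension is possible with distortion about $\sqrt{\log n}$ [2], or for metrics of bounded doubling dimension [18]. The recent result for $1<p<\infty$ [20] embeds into $\ell_p^k$ itself, which by [6] is impossible for $p=1$.

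**Embeddings for a range of distances.** Random parities preserve the Hamming distances in a given range using few coordinates. This goes back to Kushilevitz, Ostrovsky and Rabani [14], and Bartal and Gottlieb [5] give range embeddings for $\ell_p$. Distances far below the range can be expanded by a large factor, and removing this expansion is our main task. A related one-sided guarantee, for a single threshold, is given by the vector signatures of Goswami, Pagh, Silvestri and Sivertsen [24, Chapter 4].

**Techniques.** Besides the stopping rule we use several known tools.

- Averaging over the partition generated by a few functions is the idea behind the uniform approximation property of $L_p$, due to Pełczyński and Rosenthal [21].
- Telescoping the growth of balls over scales is central in [10, 13].
- Partitions of unity that lose only the logarithm of the local growth appear in [7, 15].
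- Contracting very short distances and reusing coordinates for distant scales are standard, see [3, 4].
- Reducing dimension by sampling coordinates of bounded functions follows Schechtman [23].

Our contribution is to combine the local averaging operators, at scales that differ from point to point, while losing only a factor $1+\varepsilon$ in the Lipschitz constant. The resulting map is not linear, as must be expected from [8].

## 2 Preliminaries

The input is a set $S$ of $n$ points with distance function $D(x,y)=\|x-y\|_1$. A map $\Phi$ into a normed space has *distortion* $c$ if, after scaling,
$$D(x,y)/c\le\|\Phi(x)-\Phi(y)\|\le D(x,y)\quad\text{for all }x,y\in S.$$
We write $[k]=\{1,\dots,k\}$ and $t_+=\max\{t,0\}$. All constants hidden in $O$-notation are absolute.

We use two standard facts.

**Lemma 4 (Cut representation, see [9, Section 4.2]).** *For every finite $S\subseteq\ell_1$ there are weights $\mu_A\ge0$, $A\subseteq S$, such that $D(x,y)=\sum_A\mu_A|\mathbf 1_A(x)-\mathbf 1_A(y)|$ for all $x,y\in S$.*

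**Lemma 5 (Bernstein's inequality).** *Let $Z_1,\dots,Z_k$ be independent copies of a random variable $Z\in[0,M]$ with $\mathrm E[Z]\le\nu$. For $\gamma\in(0,1)$,*
$$\Pr\Big[\Big|\frac1k\sum_iZ_i-\mathrm E[Z]\Big|>\gamma\nu\Big]\le2\exp\Big(-\frac{\gamma^2k\nu}{3M}\Big).$$

## 3 Lower bound

We begin with the lower bound, which shows that the number of rows $W$ must grow if the dimension is to be subpolynomial.

**Proof of Theorem 3.** Write $n=2M$ with $M=2^h$. For $0\le i\le M$ let $z_i\in\{0,1\}^M$ be the indicator vector of $[i]$. For each dyadic interval $I=(s,t]\subseteq[M]$ of length at least 2, with midpoint $u=(s+t)/2$, let
$$v_I=z_s+\mathbf 1_{(u,t]}.$$
This gives $(M+1)+(M-1)=n$ distinct points. Both $z_u$ and $v_I$ have distance $|I|/2$ to each of $z_s$ and $z_t$, and $D(z_u,v_I)=|I|$.

Consider an embedding with distortion $1+\varepsilon$, scaled so that it expands no distance. For each $I$, some row keeps $z_u$ and $v_I$ at distance at least $(1-\varepsilon)|I|$. We say that this row *serves* $I$. Since $\sum_I|I|/M=h$, there is a row $F:S\to\ell_1^k$ with
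$$\sum_{I\text{ served by }F}|I|/M\ge h/W.\tag{1}$$

Let $I$ be served by $F$, and put $\alpha=F(z_u)-F(z_s)$ and $\beta=F(z_t)-F(z_u)$. We have
$$\alpha-\beta=2\big(F(z_u)-F(v_I)\big)+\big(F(v_I)-F(z_s)\big)+\big(F(v_I)-F(z_t)\big).$$
As $F$ expands no distance,
$$\|\alpha-\beta\|_1\ge2(1-\varepsilon)|I|-|I|=(1-2\varepsilon)|I|.\tag{2}$$

We now use $F$ to encode a uniformly random $U\in[M]$. The vector $g=F(z_U)-F(z_{U-1})$ has norm at most 1. Let the message $Y$ be $(i,\operatorname{sign}g_i)$ with probability $|g_i|$ for $i\in[k]$, and a blank symbol with the remaining probability. There are at most $2k+1$ messages.

Let $P_0$ and $P_1$ be the distributions of $Y$ given that $U$ lies in the left and right half of $I$. Then $P_0(i,+)-P_0(i,-)=2\alpha_i/|I|$, and the same holds for $P_1$ with $\beta$. By (2), the total variation distance between $P_0$ and $P_1$ is at least $1-2\varepsilon$. Given $U\in I$, we can therefore guess from $Y$ which half contains $U$, with error probability at most $\varepsilon$.

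By Fano's inequality, $Y$ carries at least $1-H_2(\varepsilon)$ bits of information about that half. The chain rule over the bits of $U$, together with (1), gives
$$\log_2(2k+1)\ge \mathrm I(U;Y)\ge\frac hW\big(1-H_2(\varepsilon)\big).\qquad\square$$

## 4 Overview of approach

We split the distances into ranges $[a,Qa]$ and build one short *signature* for each range. The maximum in the target norm then picks out the signature that suits a given pair. For this to work, a signature must not expand *any* distance, including distances far below its range.

After truncating the large distances, the points are $0/1$ functions on a probability space, and we would like to sample a few coordinates. The difficulty is that a very close pair may differ in a sampled coordinate and be pushed far apart. So before sampling we replace each point by a nearby *smooth* function. The distance between two smooth functions is not concentrated on a tiny set of coordinates. The two key ideas are:

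1. **Brute force.** Given $m$ landmark points, we group the coordinates by the $2^m$ possible patterns on the landmarks and average within each group. This expands no distance and makes all differences smooth. It also barely moves the points that are close to a landmark. We can afford $m\approx\sqrt{\ln n}$.
2. **Adaptive stopping.** Each point looks at smaller and smaller balls around itself. The number of points in the ball can drop by a factor $m$ at most $\ln n/\ln m$ times. At a level where it does not drop, $m$ landmarks are enough for all nearby points that stop at that level.

Neighboring points may stop at different levels or use different landmarks. We make both choices gradually, so that the cost of a disagreement is a small fraction of the distance between the points.

## 5 Upper bound

### 5.1 Smoothness

In Sections 5.1–5.4, $\Omega$ is a finite probability space in which every outcome has positive probability. For $f:\Omega\to\mathbb R$ we write $\|f\|_{L_1}=\mathrm E|f|$ and $\|f\|_\infty=\max|f|$. We let $X$ be a set of at most $n$ functions $\Omega\to\{0,1\}$, with distance $\rho(x,y)=\|x-y\|_{L_1}$ and balls $B(x,r)=\{y\in X:\rho(x,y)\le r\}$.

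**Theorem 6 (Smoothing).** *For $n\ge16$ and $\gamma\in(0,1)$ there is a number $K=n^{O(\eta(n,\gamma))}$ such that the following holds. For every $X$ as above and every $\delta\in(0,1)$ there is a map $T:X\to[0,1]^\Omega$ such that for all $x,y\in X$:*

- *(a)* $\|Tx-x\|_{L_1}\le\delta$,
- *(b)* $\|Tx-Ty\|_{L_1}\le(1+\gamma)\rho(x,y)$,
- *(c)* $\|Tx-Ty\|_\infty\le(K/\delta)\rho(x,y)$.

We set
$$m=\lceil\sqrt{\ln n}\,\rceil\ge2,\qquad J=\lceil\ln n/\ln m\rceil,\qquad\Lambda=32/\gamma.$$
The construction has levels $j=1,\dots,2J$. Starting from $r_0=\delta$, level $j$ has three radii
$$R_j=\frac{r_{j-1}}9,\qquad s_j=\frac{\gamma R_j}{144\ln m},\qquad r_j=e^{-\Lambda}s_j.$$
Note that $r_j<s_j<R_j/2$. Finally, let $\tau=2^{-m}r_{2J}$.

### 5.2 The brute force step

Let $L\subseteq X$ be a set of at most $m$ *landmarks*. Put two outcomes of $\Omega$ in the same class if every $z\in L$ takes the same value on both. There are at most $2^m$ classes, and we call a class *heavy* if its probability is at least $\tau$. For $f:\Omega\to\mathbb R$, let $E_Lf$ be equal to the mean of $f$ on each heavy class, and equal to 0 on the other classes.

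**Lemma 7.** *The map $E_L$ is linear and sends $[0,1]^\Omega$ to itself. For every $f$,*
$$\|E_Lf\|_{L_1}\le\|f\|_{L_1}\qquad\text{and}\qquad\|E_Lf\|_\infty\le\|f\|_{L_1}/\tau.$$
*For $x\in X$ and $z\in L$ we have $\|E_Lx-x\|_{L_1}\le2\rho(x,z)+r_{2J}$.*

**Proof.** The first statement is clear. On a heavy class $C$ we have $|E_Lf|\le\mathrm E[|f|\mathbf 1_C]/\Pr[C]$, which gives both norm bounds.

A landmark $z$ is constant on each class, so $E_Lz=z$ on the heavy classes. The other classes have total probability at most $2^m\tau=r_{2J}$. Hence $\|E_Lz-z\|_{L_1}\le r_{2J}$. The last statement follows from
$$E_Lx-x=E_L(x-z)+(E_Lz-z)+(z-x).\qquad\square$$

### 5.3 The stopping rule

We say that $x\in X$ is *flat* at level $j$ if
$$|B(x,r_{j-1}/2)|\le m\,|B(x,r_j/2)|.$$
Among the points that are flat at level $j$, choose a maximal subset $N_j$ with pairwise distances greater than $r_j$. Let $t_j(x)$ be the distance from $x$ to $N_j$, or $\infty$ if $N_j$ is empty. For $z\in N_j$ define the landmark set
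$$L_{j,z}=N_j\cap B(z,2R_j).$$

**Lemma 8.** *Every $x\in X$ has $t_j(x)\le r_j$ for at least $J$ levels $j$. Every landmark set $L_{j,z}$ has at most $m$ points.*

**Proof.** The ratios $|B(x,r_{j-1}/2)|/|B(x,r_j/2)|$ are at least 1 and their product is at most $n$. So at most $\ln n/\ln m\le J$ of them exceed $m$, and $x$ is flat at $J$ or more levels. At these levels $t_j(x)\le r_j$, by the maximality of $N_j$.

For the second part let $V=B(z,2R_j+r_j/2)$. Since $4R_j+r_j/2\le r_{j-1}/2$, every $z'\in L_{j,z}$ satisfies
$$B(z',r_j/2)\subseteq V\subseteq B(z',r_{j-1}/2).$$
As $z'$ is flat, $|B(z',r_j/2)|\ge|V|/m$. These balls are disjoint subsets of $V$, so there are at most $m$ of them. $\square$

We write $E_{j,z}$ for the operator of Section 5.2 with landmarks $L_{j,z}$.

**Choosing a level.** At level $j$ the point $x$ receives the score
$$p_j(x)=\begin{cases}1&\text{if }t_j(x)\le r_j,\\[2pt] \Lambda^{-1}\ln\big(s_j/t_j(x)\big)&\text{if }r_j<t_j(x)<s_j,\\[2pt] 0&\text{if }t_j(x)\ge s_j.\end{cases}$$
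We can think of $x$ as drawing a threshold uniformly from $(0,J)$ and stopping when its total score passes the threshold. It stops at level $j$ with probability
$$w_j(x)=\frac1J\min\Big\{p_j(x),\ \Big(J-\sum_{i<j}p_i(x)\Big)_+\Big\}.$$
By Lemma 8 the scores sum to at least $J$, so $\sum_jw_j(x)=1$. If $w_j(x)>0$ then $t_j(x)<s_j$.

**Choosing landmarks.** If $w_j(x)>0$, we define for $z\in N_j$
$$b_{j,z}(x)=\big(m^{2(1-\rho(x,z)/R_j)}-1\big)_+,\qquad\varphi_{j,z}(x)=\frac{b_{j,z}(x)}{\sum_{z'\in N_j}b_{j,z'}(x)}.$$
The denominator is at least $m-1$, because some point of $N_j$ is within $R_j/2$ of $x$. At most $m$ of the terms are nonzero, because all points of $N_j$ within $R_j$ of $x$ belong to the landmark set of any one of them.

**The map.** Let $\lambda_{j,z}(x)=w_j(x)\varphi_{j,z}(x)$ when $w_j(x)>0$, and $\lambda_{j,z}(x)=0$ otherwise. For each $x$ these numbers form a probability distribution. We define
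$$Tx=\sum_{j=1}^{2J}\sum_{z\in N_j}\lambda_{j,z}(x)\,E_{j,z}x\ \in[0,1]^\Omega.$$

### 5.4 Analysis

For a level with $w_j(x)>0$, define the *error*
$$e_j(x)=3\max\{t_j(x),r_j\},\qquad\text{so that}\qquad r_{2J}\le e_j(x)\le3s_j.$$
Sums involving $e_j(x)$ range over these levels only. The proof of Theorem 6 relies on three claims, which hold for all $x,y\in X$.

*Claim 1:* If $\lambda_{j,z}(x)>0$, then $\|E_{j,z}x-x\|_{L_1}\le e_j(x)$.

*Claim 2:* $\sum_j\big(w_j(x)-w_j(y)\big)_+\,e_j(x)\le\frac\gamma4\rho(x,y)$.

*Claim 3:* If $w_j(x)>0$ and $w_j(y)>0$, then $\sum_z\big(\varphi_{j,z}(x)-\varphi_{j,z}(y)\big)_+\,e_j(x)\le\frac\gamma4\rho(x,y)$.

We first derive the theorem and then prove the claims. Throughout, $\rho$ is short for $\rho(x,y)$.

**Proof of Theorem 6.** Part (a) follows from Claim 1, since $3s_j\le\delta$.

Let $\bar w_j=\min\{w_j(x),w_j(y)\}$. At a level with $w_j(x)>0$ we have
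$$\lambda_{j,z}(x)-\lambda_{j,z}(y)\le\big(w_j(x)-w_j(y)\big)_+\varphi_{j,z}(x)+\bar w_j\big(\varphi_{j,z}(x)-\varphi_{j,z}(y)\big)_+,$$
where the last term is omitted if $\bar w_j=0$. Since $\sum_j\bar w_j\le1$, Claims 2 and 3 give
$$\sum_{j,z}\big(\lambda_{j,z}(x)-\lambda_{j,z}(y)\big)_+\,e_j(x)\le\frac\gamma2\rho.\tag{3}$$
The same holds with $x$ and $y$ exchanged.

Write $\alpha$ for a pair $(j,z)$, and let
$$\bar\lambda_\alpha=\min\{\lambda_\alpha(x),\lambda_\alpha(y)\},\qquad u_\alpha=\lambda_\alpha(x)-\bar\lambda_\alpha,\qquad v_\alpha=\lambda_\alpha(y)-\bar\lambda_\alpha.$$
Put $\theta=\sum_\alpha u_\alpha=\sum_\alpha v_\alpha=1-\sum_\alpha\bar\lambda_\alpha$. By linearity,
$$Tx-Ty=\sum_\alpha\bar\lambda_\alpha E_\alpha(x-y)+\sum_\alpha u_\alpha E_\alpha x-\sum_\alpha v_\alpha E_\alpha y.\tag{4}$$
We can rewrite this as
$$Tx-Ty=\sum_\alpha\bar\lambda_\alpha E_\alpha(x-y)+\theta(x-y)+\sum_\alpha u_\alpha(E_\alpha x-x)-\sum_\alpha v_\alpha(E_\alpha y-y).$$
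By Lemma 7 the first two terms have total $L_1$ norm at most $(1-\theta)\rho+\theta\rho=\rho$. By Claim 1 and (3), each of the last two has norm at most $\gamma\rho/2$. This proves (b).

For (c) we use (4). The first sum is at most $\rho/\tau$ in absolute value at every outcome, by Lemma 7. The other two sums take values in $[0,\theta]$, so their difference is at most $\theta$ in absolute value. Since $e_j(x)\ge r_{2J}\ge\tau$, inequality (3) gives $\theta\le\rho/\tau$. Hence $\|Tx-Ty\|_\infty\le2\rho/\tau$, and (c) holds with
$$K=\frac{2\delta}\tau=2^{m+1}\Big(\frac{1296\,e^{32/\gamma}\ln m}\gamma\Big)^{2J}.$$
We have $m=O(\sqrt{\ln n})$, $m\le\ln n$ and $J=O(\ln n/\ln\ln n)$. It follows that $\ln K=O(\eta(n,\gamma)\ln n)$. $\square$

**Proof of Claim 1.** If $\lambda_{j,z}(x)>0$ then $\rho(x,z)<R_j$ and $t_j(x)<s_j$. The point of $N_j$ nearest to $x$ is therefore within $2R_j$ of $z$, so it belongs to $L_{j,z}$. Lemma 7 bounds the error by $2t_j(x)+r_{2J}\le e_j(x)$. $\square$

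**Proof of Claim 2.** A level with $N_i=\emptyset$ gives score 0 to every point. At any other level, $|t_i(x)-t_i(y)|\le\rho$. As a function of the distance $t$, the score at level $i$ is continuous and nonincreasing, with slope at most $1/(\Lambda\max\{t,r_i\})$ in absolute value. Therefore
$$\big(p_j(x)-p_j(y)\big)_+\le\frac{3\rho}{\Lambda e_j(x)}\qquad\text{and}\qquad|p_i(x)-p_i(y)|\le\frac\rho{\Lambda r_i}.$$
From the definition of $w_j$,
$$J\big(w_j(x)-w_j(y)\big)_+\le\big(p_j(x)-p_j(y)\big)_++\sum_{i<j}|p_i(x)-p_i(y)|.$$
For $j>i$ we have $s_j\le9^{-(j-i)}r_i$, so $\sum_{j>i}e_j(x)\le r_i$. Multiplying by $e_j(x)$ and summing over $j$, we get
$$\sum_j\big(w_j(x)-w_j(y)\big)_+e_j(x)\le\frac1J\Big(2J\cdot\frac{3\rho}\Lambda+2J\cdot\frac\rho\Lambda\Big)=\frac{8\rho}\Lambda=\frac\gamma4\rho.\qquad\square$$

**Proof of Claim 3.** We drop the index $j$ and treat $b(x)$ and $\varphi(x)$ as vectors indexed by $N_j$. With $\beta=2\ln m/R_j$ we have
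$$b_z(x)+1=\exp\big(\beta\,(R_j-\rho(x,z))_+\big).$$
The exponent changes by at most $\beta\rho$ when $x$ is replaced by $y$, so
$$|b_z(x)-b_z(y)|\le\beta\rho\,\big(b_z(x)+b_z(y)+1\big).$$
The left side is nonzero for at most $2m$ points $z$. Let $M=\max\{\|b(x)\|_1,\|b(y)\|_1\}$, and recall that $M\ge m-1\ge m/2$. Then
$$\|b(x)-b(y)\|_1\le\beta\rho\,(2M+2m)\le6\beta\rho M.$$
After normalizing, $\|\varphi(x)-\varphi(y)\|_1\le2\|b(x)-b(y)\|_1/M\le12\beta\rho$. Both are probability vectors, so the positive differences sum to at most $6\beta\rho$. Finally,
$$6\beta\rho\,e_j(x)\le36\ln m\cdot\frac{s_j}{R_j}\,\rho=\frac\gamma4\rho.\qquad\square$$

### 5.5 Signatures for a range of distances

We return to the input set $S\subseteq\ell_1$. The next theorem gives a signature that is accurate on one range of distances and nearly non-expanding on all of them.

**Theorem 9 (Signatures).** *Let $n\ge16$, $\gamma\in(0,1/8)$ and $Q\ge1$. Let $k=\lceil5QK\gamma^{-4}\ln n\rceil$, with $K$ as in Theorem 6. For every $a>0$ there is a map $\sigma:S\to\mathbb R^k$ such that for all $x,y\in S$:*

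1. $\|\sigma(x)-\sigma(y)\|_1\le(1+3\gamma)D(x,y)$.
2. *If $a\le D(x,y)\le Qa$, then $\|\sigma(x)-\sigma(y)\|_1\ge(1-6\gamma)D(x,y)$.*
3. $\|\sigma(x)-\sigma(y)\|_1\le Qa/\gamma$.
4. *If $D(x,y)\le\gamma a/n$, then $\sigma(x)=\sigma(y)$.*

**Proof.** *Removing short distances.* Take the cut representation of Lemma 4. Consider the graph on $S$ that joins pairs at distance at most $\gamma a/n$, and choose a spanning forest of it. Discard every cut that separates the endpoints of a forest edge. The forest has fewer than $n$ edges, so the discarded weight is at most $\gamma a$. The remaining cuts define a distance $D'$ with
$$D-\gamma a\le D'\le D.$$
No remaining cut separates a pair with $D(x,y)\le\gamma a/n$.

*Truncating long distances.* Let $\Delta=Qa/\gamma$. Select each remaining cut $A$ independently with probability $\frac12(1-e^{-2\mu_A/\Delta})$, and let $\Omega$ be the resulting probability space. For $\omega\in\Omega$ let $\hat x(\omega)$ be the parity of the number of selected cuts that contain $x$. Multiplying the biases of the cuts that separate $x$ and $y$ gives
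$$\rho(\hat x,\hat y)=\tfrac12\big(1-e^{-2D'(x,y)/\Delta}\big).$$
Since $t-t^2/2\le1-e^{-t}\le t$ for $t\ge0$,
$$D'(x,y)\big(1-D'(x,y)/\Delta\big)\le\Delta\,\rho(\hat x,\hat y)\le D'(x,y).\tag{5}$$

*Smoothing.* Apply Theorem 6 to $X=\{\hat x:x\in S\}$ with $\delta=\gamma^2/Q$, so that $\Delta\delta=\gamma a$. Let $g_x=\Delta\cdot T\hat x$. Fix a pair of distinct points, write $D=D(x,y)$, and consider the random variable $Z=|g_x(\omega)-g_y(\omega)|$. By (5) and parts (b) and (c) of Theorem 6,
$$\mathrm E[Z]\le(1+\gamma)D\qquad\text{and}\qquad Z\le(K/\delta)D.$$
If $a\le D\le Qa$, then $D'(x,y)\ge(1-\gamma)D$ and $D'(x,y)/\Delta\le\gamma$. In this case (5) and part (a) give
$$\mathrm E[Z]\ge(1-\gamma)^2D-2\gamma a\ge(1-4\gamma)D.$$

*Sampling.* Draw $\omega_1,\dots,\omega_k$ independently from $\Omega$ and let
$$\sigma(x)=\tfrac1k\big(g_x(\omega_1),\dots,g_x(\omega_k)\big).$$
By Lemma 5 with $\nu=2D$, the value $\|\sigma(x)-\sigma(y)\|_1$ differs from $\mathrm E[Z]$ by more than $2\gamma D$ with probability at most
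$$2\exp\Big(-\frac{2\gamma^2k\delta}{3K}\Big)\le2n^{-10/3}\le n^{-2}.$$
By a union bound, some choice of samples gives properties 1 and 2 for all pairs. Property 3 holds because every coordinate of $\sigma$ lies in $[0,\Delta/k]$. Property 4 holds because $\hat x=\hat y$ for such pairs. $\square$

### 5.6 The embedding

Properties 3 and 4 allow ranges that are far apart to share the same coordinates. We deal the ranges out to the $W$ rows in cyclic order.

**Proof of Theorem 1.** Set
$$\gamma=\varepsilon/21,\qquad Q=(n/\gamma^3)^{1/(W-1)}.$$
For each integer $i$ such that some distance in $S$ lies in $[Q^i,Q^{i+1})$, let $\sigma_i$ be the signature of Theorem 9 with $a=Q^i$. For all other $i$ let $\sigma_i=0$. Every $\sigma_i$ then has properties 1, 3 and 4, and only finitely many are nonzero. Row $w$ of the embedding is
$$\Phi_w(x)=\sum_{i\equiv w\ (\mathrm{mod}\ W)}\sigma_i(x)\ \in\mathbb R^k.$$

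Fix distinct points $x,y$ at distance $D$, and fix a row $w$. Let $i^*$ be the largest integer congruent to $w$ modulo $W$ with $D>\gamma Q^{i^*}/n$. By property 4, the signatures in this row with larger index agree on $x$ and $y$. By property 3, those with smaller index contribute at most
$$\sum_{l\ge1}\frac{Q^{i^*-lW+1}}\gamma\le\frac{2Q^{i^*}}{\gamma\,Q^{W-1}}=\frac{2\gamma^2Q^{i^*}}n<2\gamma D.$$
Hence
$$\Big|\,\|\Phi_w(x)-\Phi_w(y)\|_1-\|\sigma_{i^*}(x)-\sigma_{i^*}(y)\|_1\Big|\le2\gamma D.\tag{6}$$
By property 1, the distance in every row is at most $(1+5\gamma)D$.

Now let $i$ satisfy $Q^i\le D<Q^{i+1}$, and consider the row containing $\sigma_i$. We have $\gamma Q^i/n<D$ and $\gamma Q^{i+W}/n=Q^{i+1}/\gamma^2>D$, so $i^*=i$ in this row. By (6) and property 2, the distance in this row is at least $(1-8\gamma)D$.

The distortion is therefore at most $(1+5\gamma)/(1-8\gamma)\le1+\varepsilon$. The number of columns is
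$$k=O\big(n^{1/(W-1)}\,K\,\gamma^{-7}\ln n\big)\le n^{\frac1{W-1}+O(\eta(n,\varepsilon))},$$
since $K$, $1/\gamma$ and $\ln n$ are all at most $n^{O(\eta(n,\varepsilon))}$. $\square$

## 6 Conclusion

We have shown that the polynomial barrier for $\ell_1$ dimension reduction depends on the target norm. With the maximum of $O(\log\log n)$ copies of the $\ell_1$ norm, $n^{o(1)}$ dimensions preserve all distances up to a factor $1+\varepsilon$. For a constant number $W\ge2$ of copies, the best exponent lies between $(1-H_2(\varepsilon))/W$ and $1/(W-1)$.

Our results do not determine the optimal dimension when the norm is unrestricted. The exponent in Corollary 2 tends to zero slowly because the brute force step pays $2^m$ for $m$ landmarks. A cheaper local step would allow a larger $m$ and fewer levels.

**Open problem 1.** Does every set of $n$ points in $\ell_1$ embed with constant distortion into a normed space of dimension $(\log n)^{O(1)}$?

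**Open problem 2.** Find the optimal exponent for embeddings into $\ell_\infty^W(\ell_1^k)$ when $W$ is constant and $\varepsilon$ is small.
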